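\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\sub}{\subset}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\diag}{\operatorname{diag}}

\title{The threshold for odd cycle-complete Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $r(C_\ell,K_n)$ be the least $N$ for which every $N$-vertex graph has a cycle of length $\ell$ or an independent set of size $n$. These numbers are of order $\ell n$ for long cycles and much larger for short ones. In 1978, Erd\H{o}s, Faudree, Rousseau and Schelp asked where the transition occurs. Keevash, Long and Skokan located it up to a constant factor.

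We determine the growth rate for all long odd cycles: as $\ell\to\infty$ through odd values,
\[ r(C_\ell,K_n)=n\big(\ell+n^{2/\ell}\big)^{1+o(1)} \]
uniformly in $n\ge2$. We also show that for odd $\ell$ the estimate $r(C_\ell,K_n)=O(\ell n)$ has a sharp threshold at $\ell=2\log n/\log\log n$. The upper bounds hold for even $\ell$ too. The lower bounds come from a construction based on Ramanujan complexes.
\end{abstract}

\section{Introduction}

The Ramsey number $r(G,H)$ of two graphs is the least $N$ for which any colouring of the edges of $K_N$ in red and blue produces a red $G$ or a blue $H$. Taking $H=K_n$ gives one of the basic questions of extremal graph theory: how large an independent set is forced by forbidding $G$? For the triangle, $r(K_3,K_n)$ has order $n^2/\log n$, by work of Ajtai, Koml\'os and Szemer\'edi \cite{AKS} and Kim \cite{Kim}. For general fixed cliques the exponent was found only recently, by Brada\v{c} \cite{Bradac}.

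Our subject is the case $G=C_\ell$, where there are two very different regimes. The disjoint union of $n-1$ cliques of order $\ell-1$ gives the bound of Chv\'atal and Harary \cite{CH},
\begin{equation}\label{eq:CH}
r(C_\ell,K_n)\ge(\ell-1)(n-1)+1 .
\end{equation}
For long cycles this is the truth. Equality was proved by Bondy and Erd\H{o}s \cite{BE} for $\ell\ge n^2-2$, by Nikiforov \cite{Nik} for $\ell\ge4n+2$, and by Keevash, Long and Skokan \cite{KLS} for $\ell\ge C\log n/\log\log n$, with $C$ a large constant. The finitely many remaining cases of the conjecture of Erd\H{o}s, Faudree, Rousseau and Schelp \cite{EFRS}, that equality holds for $\ell\ge n\ge3$ unless $\ell=n=3$, were settled in \cite{OpenAI}; see also \cite{CZZ}.

For short cycles \eqref{eq:CH} is far from the truth. The general upper bound, from \cite{EFRS}, is
\begin{equation}\label{eq:EFRS}
r(C_\ell,K_n)=O\big(\ell\, n^{1+1/\lfloor(\ell-1)/2\rfloor}\big),
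\end{equation}
with logarithmic savings for fixed $\ell$ in \cite{CLRZ,Sud}. Random graphs give lower bounds with exponent $1+1/(\ell-2)$, as shown by Spencer \cite{Spencer}. For fixed odd $\ell$ this exponent has been increased by Mubayi and Verstra\"ete \cite{MV} and Conlon, Mattheus, Mubayi and Verstra\"ete \cite{CMMV} when $\ell\in\{5,7\}$, and by Campos, Jenssen, Michelen, Pfender and Sahasrabudhe \cite{CJMPS} when $\ell>7$. It is suggested in \cite{CMMV} that the exponent in \eqref{eq:EFRS} is the right one for odd cycles.

Erd\H{o}s et al.\ \cite{EFRS} asked at which $\ell$ one regime gives way to the other. Keevash, Long and Skokan \cite{KLS} showed that the answer is $\Theta(\log n/\log\log n)$, by pairing their upper bound with the estimate $r(C_\ell,K_n)>n\log n$ for $\ell\le(1-\eps)\log n/\log\log n$. They raised the problem of finding asymptotics, and pointed to a possible connection with the Moore bound. Our main result describes both regimes for long odd cycles by a single formula.

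\begin{thm}\label{thm:main}
For every $\eps\in(0,1)$ there is $C$ such that for all odd $\ell\ge C$ and all $n\ge2$,
\[ \tfrac13\, n\big(\ell+n^{(2-\eps)/\ell}\big)\ \le\ r(C_\ell,K_n)\ \le\ Cn\big(\ell+n^{(2+\eps)/\ell}\big). \]
The upper bound also holds for even $\ell\ge C$.
\end{thm}

For example, if $\ell\sim c\log n/\log\log n$ is odd then $r(C_\ell,K_n)=n(\log n)^{\max(1,2/c)+o(1)}$. The transition in order of magnitude is therefore sharp, and its constant is $2$.

\begin{thm}\label{thm:threshold}
For every $\eps\in(0,1)$ there is $C$ such that the following hold for $n\ge C$.
\begin{enumerate}[(i)]
\item If $\ell\ge(2+\eps)\frac{\log n}{\log\log n}$ then $r(C_\ell,K_n)\le C\ell n$.
\item If $\ell$ is odd and $3\le\ell\le(2-\eps)\frac{\log n}{\log\log n}$ then $r(C_\ell,K_n)\ge n(\log n)^{1+\eps/4}$.
\end{enumerate}
\end{thm}

\noindent\emph{Remarks:} Logarithms are to base $2$ unless another base is shown. Theorem \ref{thm:threshold} concerns the order of magnitude of $r(C_\ell,K_n)$. It shows that equality in \eqref{eq:CH} fails for odd $\ell$ up to $(2-o(1))\log n/\log\log n$, but we do not determine the point from which equality holds.

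\medskip
Both theorems follow from the next two results. The first doubles the exponent $1/\ell$ supplied by random graphs, and does so with $\ell$ allowed to grow with $n$. The second turns the product in \eqref{eq:EFRS} into a sum.

\begin{thm}\label{thm:lower}
For every $\eps\in(0,1)$ there is $C$ such that, for all integers $\ell\ge C$ and $n\ge C^\ell$, some graph on at least $n^{1+(2-\eps)/\ell}$ vertices has no odd cycle of length at most $\ell$ and no independent set of size $n$.
\end{thm}

\begin{thm}\label{thm:upper}
For every $\eps\in(0,1)$ there is $C$ such that, for all $\ell\ge C$, every $C_\ell$-free graph $G$ on $N$ vertices satisfies $N\le C\big(\ell+N^{(2+\eps)/\ell}\big)\alpha(G)$.
\end{thm}

We now outline the proofs and the layout of the paper. Section \ref{sec:prelim} collects tools, and Section \ref{sec:lower} proves Theorem \ref{thm:lower}. There we find an involution $\sigma$ of a Ramanujan complex that moves every vertex almost as far as the Moore bound permits. Joining each vertex $x$ to the neighbours of $\sigma x$ gives a graph with no short odd cycle, but its eigenvalues only yield the exponent $1/\ell$. We gain a factor of two by replacing vertices with random subsets of $m$-dimensional cubes in the complex. Such a subset has diameter about $m/2$, yet it is almost as unlikely to lie in a given small set as a random walk of length $m$.

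Theorem \ref{thm:upper} occupies Sections \ref{sec:layers}--\ref{sec:upper}. The proof of \eqref{eq:EFRS} pays a factor of about $N^{2/\ell}$ to pass to mutually non-adjacent layers of breadth first search trees, and then a factor of $\ell$ to find independent sets in them. In Section \ref{sec:layers} we instead cover a constant proportion of the graph by layers, so that a typical vertex is adjacent to only about $N^{2/\ell}$ of them. In Section \ref{sec:cells} we cut the layers into cells of size at most $\ell^2$. In Section \ref{sec:upper} we show that if $\alpha(G)$ is small then the edges between cells are redundant enough to give a cycle of length exactly $\ell$.

\section{Preliminaries}\label{sec:prelim}

After fixing notation, we record some elementary tools and then the facts that we need about Ramanujan complexes.

\subsection{Notation}

We write $v(G)$, $e(G)$, $\alpha(G)$ and $\chi(G)$ for the number of vertices, number of edges, independence number and chromatic number of $G$. The length of a path is its number of edges, and $\dist_G$ denotes distance in $G$. For $S\sub V(G)$, the set $N_G(S)$ consists of all vertices with a neighbour in $S$; it may intersect $S$. When $G$ is clear and $W\sub V(G)$, we abbreviate $N_{G[W]}$ and $\dist_{G[W]}$ to $N_W$ and $\dist_W$.

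\subsection{Tools}

Our only way of finding independent sets is the following form of Tur\'an's theorem. The argument is the one that bounds the fractional chromatic number by the local chromatic number in \cite{KPS}.

\begin{prop}\label{prop:indep}
If $V(H)$ is partitioned into independent sets $I_1,\dots,I_t$ then
\[ v(H)^2\le\alpha(H)\Big(v(H)+\sum_j|N_H(I_j)|\Big). \]
\end{prop}

\begin{proof}
Let $d^*(v)$ count the sets $I_j$ containing a neighbour of $v$, so that $\sum_vd^*(v)=\sum_j|N_H(I_j)|$. Order the sets at random, and select $v$ if its own set precedes these $d^*(v)$ sets. The selected vertices are independent, and their expected number is $\sum_v1/(1+d^*(v))$. Now apply convexity.
\end{proof}

\begin{prop}\label{prop:ball}
Every $N$-vertex graph $H$ has a ball of radius at most $\log N$ that induces a graph of chromatic number at least $\chi(H)/(1+\log N)$.
\end{prop}

\begin{proof}
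Suppose all such balls are $k$-colourable. Let $B_i$ be the ball of radius $i$ about some vertex, and take the first $i$ with $|B_{i+1}|\le2|B_i|$; then $i\le\log N$. Colour $B_i$, delete $B_{i+1}$, and repeat in the remaining graph. This properly colours at least half of the vertices with $k$ colours. Repeating on the uncoloured vertices, we finish in at most $1+\log N$ rounds.
\end{proof}

\begin{thm}[Erd\H{o}s and Gallai \cite{EG}]\label{thm:EG}
If $H$ has no path on $k$ vertices then $e(H)\le kv(H)/2$.
\end{thm}

We also use two standard properties of expanders.

\begin{prop}\label{prop:walk}
Suppose the transition matrix $\mathbf P$ of a symmetric Markov chain on a finite set $X$ has norm at most $\theta$ on the functions of mean zero. Let $Y\sub X$ have size $\mu|X|$.
\begin{enumerate}[(i)]
\item If there is a set $Y'$ with $|Y'|=|Y|$ and no transition from $Y'$ to $Y$, then $\mu\le\theta$.
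\item A walk of $m$ steps from a uniformly random start lies in $Y$ with probability at most $(\mu+\theta)^m$.
\end{enumerate}
\end{prop}

\begin{proof}
Use the uniform probability measure on $X$, and write $\mathbf P=\mathbf J+\mathbf E$, where $\mathbf J$ is the projection to constants and $\|\mathbf E\|\le\theta$. For (i), we have $0=\langle1_{Y'},\mathbf P1_Y\rangle\ge\mu^2-\theta\mu$. For (ii), let $\Pi$ be multiplication by $1_Y$. The probability is $\langle1_Y,(\Pi\mathbf P\Pi)^m1_Y\rangle$, and $\|\Pi\mathbf P\Pi\|\le\mu+\theta$.
\end{proof}

\subsection{Ramanujan complexes}\label{sub:LSV}

We use the complexes of Lubotzky, Samuels and Vishne \cite{LSV1,LSV2}, which are built from the lattices of Cartwright and Steger \cite{CS}. Let $q=3$ and let $d\ge5$ be prime. Put $R=\mb F_q[y,y^{-1},(1+y)^{-1}]$, and let $\mc A$ be the $R$-algebra generated by $\mb F_{q^d}$ and an element $z$, subject to
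\[ z\xi=\xi^qz\quad(\xi\in\mb F_{q^d}),\qquad z^d=1+y . \]
Let $\Nrd:\mc A\to R$ be the reduced norm. Let $\mc B$ be the set of conjugates of $1-z^{-1}$ by elements of $\mb F_{q^d}^\times$, and let $\Gamma$ be the subgroup of $\mc A^\times/R^\times$ generated by $\mc B$. Write $\mb K=\mb F_q((y))$, $\mc O=\mb F_q[[y]]$ and $L_0=\mc O^d$. A \emph{lattice} is a free $\mc O$-submodule $L\sub\mb K^d$ of rank $d$, and $[L]$ is its class up to scaling.

\begin{thm}[{\cite[Sections 3, 4 and 6]{LSV2}}]\label{thm:LSV}
Let $g\in\mb F_q[y]$ be irreducible of degree $s\ge2$.
\begin{enumerate}[(i)]
\item The completions of $\mc A\otimes_R\mb F_q(y)$ at $y=-1$ and $y=\infty$ are division algebras. The $g$-adic completion of $\mc A$ is the algebra of $d\times d$ matrices over the $g$-adic completion of $R$.
\item There is an embedding of $\mc A$ in $M_d(\mb K)$ under which $\Nrd$ is the determinant. Each $b\in\mc B$ has entries in $\mc O$ and determinant $y/(1+y)$. The map $b\mapsto bL_0$ is a bijection from $\mc B$ to the $(q^d-1)/(q-1)$ sublattices of index $q$ in $L_0$. The group $\Gamma\le PGL_d(\mb K)$ acts simply transitively on the classes of lattices.
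\item Reduction modulo $g$ maps $\Gamma$ onto a group $X$ with $PSL_d(q^s)\le X\le PGL_d(q^s)$. The operator $\mathbf Af(x)=\sum_{b\in\mc B}f(xb)$ on $\mb C^X$ is normal, and it has norm at most $dq^{(d-1)/2}$ on the orthogonal complement of the one-dimensional characters of $X$.
\end{enumerate}
\end{thm}

The norm bound in (iii) is the Ramanujan property \cite[Theorem 1.1]{LSV1}. It rests on Lafforgue's theorem \cite{Laf} and on the global Jacquet--Langlands correspondence in positive characteristic. The latter was assumed in \cite{LSV1} and has since been proved by Badulescu and Roche \cite{BR}.

\section{The lower bound}\label{sec:lower}

This section proves Theorem \ref{thm:lower}. We keep the notation of Subsection \ref{sub:LSV}, and assume that $d$ does not divide $q^s-1$. Then $X=PGL_d(q^s)\cong SL_d(q^s)$ is a non-abelian simple group, and $|X|\le q^{d^2s}$.

A \emph{step} in $\Gamma$ or $X$ is right multiplication by $b(b')^{-1}$ for some $b,b'\in\mc B$. Let $\dist(x,x')$ be the least number of steps from $x$ to $x'$ in $X$. This distance is symmetric and invariant under left multiplication. Choosing $b$ and $b'$ uniformly and independently gives a symmetric random walk on $X$ with transition matrix $\mathbf A\mathbf A^*/|\mc B|^2$. As $X$ is perfect and $q^{d-1}\le|\mc B|\le q^d$, Proposition \ref{prop:walk} applies to this walk with
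\[ \theta=d^2q^{1-d}. \]

\subsection{Antipodes}

Let $\sigma\in X$ be the involution $\diag(1,-1,\dots,-1)$, which has determinant $1$ as $d$ is odd. We bound $\dist(x,\sigma x)$ by a divisibility argument in the spirit of the girth estimate of Lubotzky, Phillips and Sarnak \cite{LPS}; related bounds for complexes appear in \cite{LM,EGL}. There are about $q^{2d}$ choices for a step, so a ball could fill $X$ at radius about $ds/2$. The next lemma gives almost twice this distance.

\begin{lem}\label{lem:antipode}
Every $x\in X$ satisfies $\dist(x,\sigma x)\ge(d-1)s$.
\end{lem}

\begin{proof}
Suppose $w\in\mc A^\times$ is a product of $j$ elements of the form $b(b')^{-1}$, and that its image in $X$ is $x^{-1}\sigma x$. We compare the zeros and poles of $f=\Nrd(1+w)\in R$.

As $\Nrd(w)=1$, the reduction of $w$ modulo $g$ lies in $SL_d(q^s)$. The only $d$th root of unity in $\mb F_{q^s}$ is $1$, so this reduction is conjugate to the matrix $\diag(1,-1,\dots,-1)$ itself. Hence $1+w$ has rank one modulo $g$, and $g^{d-1}$ divides $f$.

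At $y=-1$ and $y=\infty$ the completion is a division algebra, on which the order of vanishing of the reduced norm is a valuation. Here $w$ is a unit, so $1+w$ is integral and $f$ has no pole. At $y=\infty$ the element $z^{-1}$ lies in the maximal ideal. Thus every $b\in\mc B$, and so also $w$, is congruent to $1$. It follows that $1+w\equiv2$ is a unit, and $f\ne0$.

The only possible pole of $f$ is therefore at $y=0$. Each $b\in\mc B$ has Smith normal form $\diag(y,1,\dots,1)$ over $\mc O$. So the minors of $b$ have no pole, and those of $b^{-1}$ have at most a simple pole. By the Cauchy--Binet formula, every minor of $w$ has a pole of order at most $j$. The same holds for $f=\det(1+w)$, the sum of the principal minors of $w$. A nonzero rational function has as many zeros as poles, so $j\ge(d-1)s$.
\end{proof}

Call $Y\sub X$ \emph{free} if there are no $x,x'\in Y$ with $\dist(\sigma x,x')\le1$. By Proposition \ref{prop:walk} (i) with $Y'=\sigma Y$, a free set has density at most $\theta$. By part (ii), the random walk of $m$ steps lies in a given free set with probability at most $(2\theta)^m$.

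\subsection{Cubes}

Next we map a cube randomly into $X$, so that its geodesics behave almost like random walks. For $\omega\in\{0,1\}^m$ and $0\le i\le m$, let $\omega^{(i)}$ be obtained from $\omega$ by flipping its first $i$ coordinates.

\begin{lem}\label{lem:cube}
Suppose $2m\le d$. There is a random map $\phi:\{0,1\}^m\to X$ such that
\begin{enumerate}[(i)]
\item $\dist(\phi(\omega),\phi(\omega'))$ is always at most the Hamming distance between $\omega$ and $\omega'$;
\item for every free set $Y$ and every $\omega$, the probability that $\phi(\omega^{(i)})\in Y$ for all $0\le i\le m$ is at most $p_0:=2q^{4m^2}(2\theta)^m$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\mathbf G=PGL_d(\mb K)$ and $\mathbf H=PGL_d(\mc O)$, and let $\Lambda$ be the kernel of $\Gamma\to X$. By simple transitivity, each element of $\mathbf G$ is uniquely of the form $\gamma h$ with $\gamma\in\Gamma$ and $h\in\mathbf H$. Define $\pi:\Lambda\backslash\mathbf G\to X$ by $\pi(\Lambda\gamma h)=\Lambda\gamma$. As $\mathbf G$ is unimodular, Haar measure induces a probability measure on $\Lambda\backslash\mathbf G$ that is invariant under right multiplication. A random point $\mathbf g$ for this measure has the form $\Lambda\gamma h$, where $\Lambda\gamma$ is uniform in $X$ and $h$ is an independent Haar random element of $\mathbf H$. We set
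\[ \phi(\omega)=\pi(\mathbf g\,a_\omega),\quad\text{where}\quad a_\omega=\diag(y^{\omega_1},y^{-\omega_1},\dots,y^{\omega_m},y^{-\omega_m},1,\dots,1). \]

Suppose two lattices, in the classes $\gamma[L_0]$ and $\gamma'[L_0]$, have a common sublattice of index $q$ in each. By Theorem \ref{thm:LSV} (ii), we have $\gamma b=\gamma'b'$ for some $b,b'\in\mc B$, so $\gamma'$ is one step from $\gamma$. If $\omega$ and $\omega'$ differ in one coordinate, this applies to $a_\omega L_0$ and $a_{\omega'}L_0$, and to their images under any element of $GL_d(\mb K)$. This proves (i).

For (ii), let $a_i=a_{0^{(i)}}$, where $0$ is the zero vector. Let $\tau\in\mathbf H$ be the permutation matrix that swaps coordinates $2j-1$ and $2j$ whenever $\omega_j=1$. Then $a_{\omega^{(i)}}=a_\omega\tau a_i\tau^{-1}$, so $\phi(\omega^{(i)})=\pi(\mathbf ga_\omega\tau a_i)$. As $\mathbf ga_\omega\tau$ has the same law as $\mathbf g$, we may assume $\omega=0$.

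Now $\phi(0^{(i)})=\Lambda\gamma\gamma_i$, where $\gamma_i\in\Gamma$ is defined by $\gamma_i[L_0]=[ha_iL_0]$. The sequence $(\gamma_0,\dots,\gamma_m)$ is independent of $\Lambda\gamma$, starts at the identity, and moves by steps. The probability that it takes any given value is at most the measure of the stabiliser of $[a_mL_0]$ in $\mathbf H$. To bound this, write $a_m=\diag(y^{e_1},\dots,y^{e_d})$. If a matrix $h\in GL_d(\mc O)$ fixes $[a_mL_0]$ then it fixes $a_mL_0$, so $h_{ij}\equiv0\pmod y$ whenever $e_i>e_j$. There are at least $2m(d-2m)$ such entries, and $|GL_d(q)|\ge q^{d^2}/2$. So the stabiliser has measure at most $2q^{-2m(d-2m)}$.

The random walk on $\Gamma$ follows any given sequence of $m$ steps with probability at least $|\mc B|^{-2m}\ge q^{-2md}$. Hence any event for the sequence $(\phi(0^{(i)}))_{i\le m}$ is at most $2q^{4m^2}$ times as likely as the same event for the random walk on $X$ from a uniform start. This gives (ii).
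\end{proof}

We can now halve the diameter at essentially no cost, by sampling points from the cube.

\begin{lem}\label{lem:sample}
Let $0<\eta\le1/20$, let $m$ be sufficiently large in terms of $\eta$, and suppose $m/\eta\le d\le3m/\eta$. There is a random set $S\sub X$, always of diameter at most $(1+\eta)m/2$, such that
\[ \mb P(S\sub Y)\le q^{-(1-5\eta)dm}\quad\text{for every free set }Y. \]
\end{lem}

\begin{proof}
Take $m^4$ independent uniform points of $\{0,1\}^m$. By Hoeffding's inequality, their pairwise distances are all at most $(1+\eta)m/2$ with probability at least $1-m^8e^{-\eta^2m/2}\ge1/2$. Condition on this event, and let $S$ be the image of the points under an independent map $\phi$ from Lemma \ref{lem:cube}. The bound on the diameter is then immediate.

Fix a free set $Y$. Call $\phi$ \emph{heavy} if $\phi^{-1}(Y)$ has density at least $1-1/(2m+2)$ in the cube. If $\phi$ is heavy then, by the union bound, at least half of all $\omega$ satisfy $\phi(\omega^{(i)})\in Y$ for every $0\le i\le m$. So $\phi$ is heavy with probability at most $2p_0$. For any $\phi$ that is not heavy, the probability that $S\sub Y$ is at most $2e^{-m^4/(2m+2)}\le2e^{-m^3/4}$. Therefore
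\[ \mb P(S\sub Y)\le4q^{4m^2}(2qd^2)^mq^{-dm}+2e^{-m^3/4}. \]
The lemma follows for large $m$, as $4m^2\le4\eta dm$ and $dm\le3m^2/\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}

The vertices of our graph will be independent copies of $S$. Passing from vertices to tuples in order to reduce the independence ratio is familiar from graph products \cite{AFWZ}, and superimposed blow-ups were used for Ramsey numbers in \cite{HHKP,CJMPS}. The final sampling argument is of the kind used in \cite{AR,MV}.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $\eta=\eps/20$ and $L=\ell^{-1}\log_qn$. By taking $C$ large, we may assume that $\ell$ and $L$ are large in terms of $\eta$. Let $m=\lfloor\sqrt{\eta L}\rfloor$. By the prime number theorem there is a prime $d$ with
\[ (2-8\eta)L\le dm\le(2-7\eta)L, \]
and then $m/\eta\le d\le3m/\eta$. Put $\rho=(1+\eta)m/2$. Let $s\ge2$ be the least integer such that $(d-1)s>\ell(\rho+1)$ and $d\nmid q^s-1$. The second condition holds for at least one of any two consecutive integers, so $s\le\ell(\rho+1)/(d-1)+3$. Hence
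\[ \log_q|X|\le d^2s\le(1+2\eta)\ell dm/2+3d^2\le(1+3\eta)\ell dm/2\le\ell L, \]
that is, $|X|\le n$.

Let $p=q^{-(1-5\eta)dm}$ and $N=\lfloor n/(6p)\rfloor$. Then $N\ge nq^{(2-18\eta)L}/7\ge n^{1+(2-\eps)/\ell}$. Take independent copies $S_1,\dots,S_N$ of the random set in Lemma \ref{lem:sample}. Define a graph $G$ on $\{1,\dots,N\}$ by joining distinct $i$ and $j$ if $\dist(\sigma x,x')\le1$ for some $x\in S_i$ and $x'\in S_j$. This relation is symmetric, since $\sigma$ acts as an isometry of order two.

Suppose $i_0i_1\dots i_{k-1}$ is a cycle of odd length $k\le\ell$, with indices taken modulo $k$. Choose $x_j\in S_{i_j}$ and $x'_j\in S_{i_{j+1}}$ with $\dist(\sigma x_j,x_j')\le1$. As $x_j'$ and $x_{j+1}$ both lie in $S_{i_{j+1}}$, we have $\dist(\sigma x_j,x_{j+1})\le\rho+1$. Going round the cycle gives
\[ \dist(\sigma x_0,x_0)=\dist(\sigma^kx_0,x_0)\le\ell(\rho+1)<(d-1)s, \]
contrary to Lemma \ref{lem:antipode}. So $G$ has no odd cycle of length at most $\ell$.

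Lemma \ref{lem:antipode} also shows that each $S_i$ is free. So if $I$ is independent in $G$ then $\bigcup_{i\in I}S_i$ is free. There are at most $2^n$ free sets. The probability that one of them contains $n$ of the sets $S_i$ is at most $2^n\binom Nnp^n\le(2e/6)^n<1$. Thus $\alpha(G)<n$ for some outcome.
\end{proof}

\section{Layers}\label{sec:layers}

We turn to the upper bound. In this section we cover a constant proportion of any graph by layers that interact sparsely, and we identify a configuration in a layer that forces a cycle of length $\ell$.

\begin{dfn}
Let $G$ be a graph, $\ell\ge4$ and $W\sub V(G)$. A set $P\sub W$ is a \emph{layer of $W$} if there is a rooted tree $T\sub G$ of depth at most $\ell/2-1$ such that $P$ is the set of deepest vertices of $T$, and $V(T)\sm P$ is disjoint from $N_W(P)$.

A partition $\mc P$ of $W$ is \emph{$\kappa$-sparse} if $\sum_{P\in\mc P}|N_W(P)|\le\kappa|W|$.
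\end{dfn}

\subsection{A sparse partition}

The next proof uses random clustering with exponentially decaying weights, an idea from distributed computing \cite{AP,LS}. The additional point is to restrict to a set on which the total weight varies slowly along edges. Without this step the argument would give $\gamma^2$ in place of $\gamma^{1+1/k}$.

\begin{lem}\label{lem:partition}
Let $G$ be an $N$-vertex graph, and let $\ell\ge4$ and $k\ge1$ be integers. Put $h=\lfloor\ell/2\rfloor-1$, $\gamma=2N^{1/h}$ and $\kappa=72\gamma^{1+1/k}$. There is $W\sub V(G)$ with $|W|\ge N/(48k)$ that has a $\kappa$-sparse partition into layers of $W$.
\end{lem}

\begin{proof}
For vertices $c$ and $v$ let $w_c(v)=\gamma^{-\dist_G(c,v)}$, which is zero if they lie in different components. Put $Z(v)=\sum_cw_c(v)\ge1$. The vertices $c$ at distance more than $h$ from $v$ contribute at most $N\gamma^{-h-1}\le1/2$ to this sum.

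If $v$ and $y$ are adjacent then $w_c(v)\le\gamma w_c(y)$ for all $c$, and vice versa. So the integers $\lfloor k\log_\gamma Z(v)\rfloor$ and $\lfloor k\log_\gamma Z(y)\rfloor$ differ by at most $k$. Choose a set $W_0$ of at least $N/(2k)$ vertices on which this integer is constant modulo $2k$. It then takes equal values at adjacent vertices of $W_0$, so
\begin{equation}\label{eq:slow}
\frac{w_c(v)}{Z(v)}\le\gamma^{1+1/k}\,\frac{w_c(y)}{Z(y)}\qquad\text{for all $c$ and all edges $vy$ of $G[W_0]$.}
\end{equation}

For each $c\in V(G)$, fix a breadth first search tree $T_c$ rooted at $c$, and take an independent uniform variable $\xi_c\in[0,1]$. Say that $c$ \emph{claims} $v\in W_0$ if $\dist_G(c,v)\le h$ and $\xi_c\le w_c(v)/Z(v)$. Each $v\in W_0$ is claimed with probability at least $1-e^{-1/2}>1/3$. In that case let $c(v)$ be the first vertex to claim it, in some fixed order.

Independently, colour $V(G)$ red and blue uniformly at random. Let $W$ consist of the claimed red vertices $v$ whose parent in $T_{c(v)}$, if there is one, is blue. Then $\mb E|W|\ge|W_0|/12$. Let $\mc P$ be the partition of $W$ according to the pair $(c(v),\dist_G(c(v),v))$.

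Consider the part $P$ given by a pair $(c,i)$, and let $T$ be the union of the paths in $T_c$ from $c$ to $P$. The vertices of $T$ at depth $i-1$ are blue, so they are not in $W$. Those at smaller depth have no neighbour in $P$. Hence $P$ is a layer of $W$.

Finally, fix $y\in W_0$. By \eqref{eq:slow}, a vertex $c$ can claim a neighbour of $y$ only if $\xi_c\le\gamma^{1+1/k}w_c(y)/Z(y)$. The expected number of such $c$ is at most $\gamma^{1+1/k}$. Each accounts for at most three parts adjacent to $y$, since the distances from $c$ to the neighbours of $y$ take at most three values. So $\Phi=\sum_P|N_W(P)|$ satisfies $\mb E\Phi\le\kappa|W_0|/24$. Some outcome therefore has $|W|-\Phi/\kappa\ge|W_0|/24$, and it has both required properties.
\end{proof}

\subsection{Cycles from combs}

We now close a path through two branches of the tree belonging to a layer. This method goes back to Bondy and Simonovits \cite{BS} and Verstra\"ete \cite{Ver}. Pendant edges take the place of the chord used in \cite{Ver}, and they deal with both parities of $\ell$.

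\begin{lem}\label{lem:comb}
Let $P$ be a layer of $W$. Suppose $G[W]$ contains a path $v_0y_0v_1y_1\dots y_{2\ell-1}v_{2\ell}$ with all $v_i\in P$, and that every vertex of the path has a neighbour in $P$ that is not on the path. Then $G$ contains $C_\ell$.
\end{lem}

\begin{proof}
Choose such neighbours $v'_i$ of $v_i$ and $y'_i$ of $y_i$; they need not be distinct. Put $u_i=v_i$ if $\ell$ is even and $u_i=v_i'$ if $\ell$ is odd. Let $U\sub P$ be the set of all the vertices $u_i$, $v_i$ and $y_i'$. Let $x$ be the deepest common ancestor of $U$ in the tree $T$ belonging to $P$, and let $a$ be its distance from $U$ in $T$, so that $1\le a\le\ell/2-1$. For $u\in U$, let $c(u)$ be the child of $x$ on the path from $x$ to $u$. Then $c$ is not constant.

Two vertices with different values of $c$ are joined in $T$ by a path of length $2a$. Its interior avoids $P\cup N_W(P)$, and so avoids all the vertices $v_i,y_i,v_i',y_i'$. Suppose $G$ is $C_\ell$-free. Then any two vertices of $U$ joined by a path of length $\ell-2a$ through these vertices have the same value of $c$. Writing $j=\lfloor\ell/2\rfloor-a\ge1$, we obtain
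\[ c(u_i)=c(v_{i+j}),\quad c(u_i)=c(v_{i-j}),\quad c(y_i')=c(u_{i+j}),\quad c(y_i')=c(u_{i+1-j}), \]
each whenever its indices are in range. (If the two vertices in one of these equations coincide, it is trivial.) For $j\le i\le2\ell-j$ it follows that
\[ c(v_i)=c(u_{i+j})=c(y_i')=c(u_{i+1-j})=c(v_{i+1}). \]
So $c$ takes a single value on $v_j,\dots,v_{2\ell-j}$. As $2\ell\ge4j$, the four equations show that it takes this value on every $u_i$, and then on every $v_i$ and $y_i'$. This is a contradiction.
\end{proof}

\section{Cells}\label{sec:cells}

Theorem \ref{thm:upper} will follow by combining Lemma \ref{lem:partition} with the next statement, whose proof occupies this section and most of the next.

\begin{lem}\label{lem:key}
Let $\ell$ be sufficiently large and $\kappa\ge1$. Suppose $G$ is $C_\ell$-free and $W\sub V(G)$ has a $\kappa$-sparse partition $\mc P$ into layers of $W$. Then
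\[ |W|\le10^6\big(\ell+\kappa\log^6\ell\big)\alpha(G). \]
\end{lem}

Write $M=|W|$ and $\Delta=\ell+\kappa\log^6\ell$. Until the lemma is proved, we suppose for a contradiction that $\alpha(G)<M/(10^6\Delta)$. Proposition \ref{prop:indep} then has the following consequence.
\begin{quote}
$(*)$ If $Y\sub W$ is partitioned into independent sets $I_j$ with $\sum_j|N_Y(I_j)|\le99\Delta M$, then $|Y|\le M/100$. In particular, this bound holds if $e(G[Y])\le49\Delta M$.
\end{quote}

Our first task is to make the parts small, while keeping the partition sparse for all but a few edges.

\begin{lem}\label{lem:cells}
There is $U\sub W$ with $|U|\ge M/3$, a partition of $U$ into sets called \emph{cells}, and a spanning subgraph $F_0$ of $G[U]$, such that
\begin{enumerate}[(i)]
\item each cell has at most $\ell^2$ vertices and contains no edge of $F_0$;
\item at most $(8\ell+4\kappa)M$ edges of $G[U]$ are missing from $F_0$;
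\item $\sum_Q|N_{F_0}(Q)|\le\kappa M$, where the sum is over all cells $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a maximal independent set in each $P\in\mc P$, and let $I$ be their union. By $(*)$ we have $|I|\le M/100$. Let $S$ be a uniformly random subset of $W\sm I$. By maximality, every vertex of $P\cap S$ has a neighbour in $P\sm S$.

Call an edge $vy$ of $G[S]$ \emph{lost} if, for some $P\in\mc P$, we have $v\in P$ and $y\notin P$, and $y$ has no neighbour in $P\sm S$. If $y$ has $j$ neighbours in $P\sm I$, then the pair $(y,P)$ causes at most $j2^{-j}\le1/2$ lost edges in expectation. So the number $\lambda$ of lost edges satisfies $\mb E\lambda\le\kappa M/2$. Hence $|S|-\lambda/(4\kappa)$ has expectation at least $0.37M$, and we may fix $S$ with $|S|\ge0.37M$ and $\lambda\le4\kappa M$.

For $P\in\mc P$, let $J_P$ be the bipartite subgraph of $G$ between $P\cap S$ and the set of vertices of $S\sm P$ that have a neighbour in $P\sm S$. By Lemma \ref{lem:comb}, neither $J_P$ nor $G[P\cap S]$ has a path on $5\ell$ vertices. Fix a depth first search forest of $J_P$. Then each edge of $J_P$ joins a vertex to one of its ancestors, and each vertex has fewer than $5\ell$ ancestors.

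List $P\cap S$ in the order of discovery by the search, and cut the list into consecutive intervals of size $\ell^2$, the last possibly smaller. For each interval except the first, discard the ancestors in $P\cap S$ of its first vertex. This discards at most $5|P|/\ell$ vertices. The nonempty remainders of the intervals, over all $P$, are the cells. Their union $U$ has size at least $0.37M-5M/\ell\ge M/3$.

Observe that if $u,v\in P\cap U$ and $u$ is an ancestor of $v$, then they lie in the same cell. Indeed, the descendants of $u$ are discovered consecutively, immediately after $u$. If $u$ and $v$ were in different intervals, then $u$ would be an ancestor of the first vertex in the interval of $v$, and would have been discarded.

We obtain $F_0$ from $G[U]$ by deleting three kinds of edges:
\begin{itemize}
\item edges inside a part of $\mc P$, of which there are at most $5\ell M/2$ by Theorem \ref{thm:EG};
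\item lost edges, of which there are at most $4\kappa M$;
\item edges $vy$ of some $J_P$, with $v\in P$ and $y$ an ancestor of $v$ in the forest of $J_P$, of which there are at most $5\ell M$.
\end{itemize}
This gives (i) and (ii). For any $y$ and $P$, the $F_0$-neighbours of $y$ in $P$ are all ancestors of $y$ in the forest of $J_P$, so they lie in a single cell by the observation. Thus (iii) follows from the sparseness of $\mc P$.
\end{proof}

\section{The upper bound}\label{sec:upper}

We continue with the setting of Section \ref{sec:cells}. The first subsection reserves a small set through which paths can return to their starting point. The second uses it to find an $\ell$-cycle, which proves Lemma \ref{lem:key}. The third deduces the theorems.

\subsection{Reserving a return set}

We want to follow any path in a large subgraph of $F_0$ by a parallel walk in the reserved set. This is possible because most edges of $F_0$ lie in bipartite graphs of large minimum degree between pairs of cells. We also use the greedy spanner of Alth\"ofer et al.\ \cite{ADDJS}.

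\begin{lem}\label{lem:return}
There is $B\sub V(G)$ with $|B|\le M/30$, a spanning subgraph $F$ of $F_0[U\sm B]$, and a $G$-neighbour $b(z)\in B$ of each non-isolated vertex $z$ of $F$, such that
\begin{enumerate}[(i)]
\item at most $10\Delta M$ edges of $G[U\sm B]$ are missing from $F$;
\item $\dist_B(b(z),b(z'))\le60\log\ell$ whenever $z,z'$ are non-isolated in $F$ and $zz'$ is either an edge of $F$ or an edge of $G$ inside a cell.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B_0\sub U$ contain each vertex independently with probability $p=1/1000$. Say that a vertex $z$ in a cell $Q$ is \emph{linked} to another cell $Q'$ if $G$ has a path $zu'u$ with $u'\in B_0\cap Q'$ and $u\in B_0\cap Q$. An edge of $F_0$ is \emph{good} if each of its ends is linked to the cell containing the other.

We claim that few edges fail to be good. Let $t=\lceil\log^2\ell\rceil$. In each bipartite graph of $F_0$-edges between two cells $Q$ and $Q'$, repeatedly delete vertices of degree less than $t$. By Lemma \ref{lem:cells} (iii), this deletes at most $t\kappa M$ edges in total. Suppose $z\in Q$ survives. Revealing $B_0\cap Q'$ and then $B_0\cap Q$ shows that $z$ fails to be linked to $Q'$ with probability at most $(1-p)^t+(1-p)^{t-1}\le\ell^{-2}$. There are at most $\kappa M$ such pairs $(z,Q')$, and each failure affects at most $\ell^2$ edges. So in expectation at most $(t+1)\kappa M$ edges of $F_0$ are not good. By Markov's inequality we may fix $B_0$ so that this number is at most $3(t+1)\kappa M$ and $|B_0|\le3pM$.

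For each cell $Q$, form an auxiliary graph on $B_0\cap Q$ by joining vertices at distance at most $5$ in $G$. Choose a maximal subgraph with no cycle of length at most $5\log\ell$. Any graph of minimum degree at least $3$ on at most $\ell^2$ vertices has such a cycle, so the chosen subgraph has at most $2|B_0\cap Q|$ edges. For each of these edges, fix a path of length at most $5$ in $G$ between its ends. Let $B$ consist of $B_0$ and the vertices of all these paths. Then $|B|\le9|B_0|\le M/30$. By maximality, for $u,u'\in B_0$ in the same cell,
\begin{equation}\label{eq:spanner}
\dist_G(u,u')\le5\quad\Longrightarrow\quad\dist_B(u,u')\le25\log\ell .
\end{equation}

Let $F$ consist of the good edges with both ends in $U\sm B$. Then (i) holds, as $8\ell+4\kappa+3(t+1)\kappa\le10\Delta$. Each non-isolated vertex $z$ of $F$ is linked to some cell. So we may fix a path $z\,b(z)\,\beta(z)$ with $b(z),\beta(z)\in B_0$ and $\beta(z)$ in the cell of $z$.

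If $zz'$ is an edge of $G$ inside a cell, then \eqref{eq:spanner} applies to $\beta(z)$ and $\beta(z')$. If $zz'\in E(F)$, take a path $zu'u$ linking $z$ to the cell of $z'$. Then \eqref{eq:spanner} applies to the pair $\beta(z),u$ and to the pair $u',\beta(z')$, and $uu'$ is an edge of $G[B]$. In either case $\dist_B(b(z),b(z'))\le50\log\ell+3$, which gives (ii).
\end{proof}

\subsection{Closing a cycle}

Our cycle will have three parts: a long path in $F$, a return path in $B$, and a short path inside one cell that adjusts the length.

\begin{proof}[Proof of Lemma \ref{lem:key}]
We have $|U\sm B|\ge0.3M$. By $(*)$ and Lemma \ref{lem:return} (i), any $Y\sub U\sm B$ with $e(F[Y])\le2\ell M$ has $|Y|\le M/100$.

Choose a maximal family of disjoint paths in $F$, each on $2\ell+1$ vertices, with no edge of $F$ between different paths. Let $A_1$ be the union of their vertex sets. Split the rest of $U\sm B$ into the set $A_2$ of vertices with an $F$-neighbour in $A_1$ and the set $A_0$ of those without. Then $e(F[A_1])\le\ell M$. Also $F[A_0]$ has no path on $2\ell+1$ vertices, so $e(F[A_0])\le2\ell M$ by Theorem \ref{thm:EG}. Hence $|A_0|,|A_1|\le M/100$, and $|A_2|\ge M/4$. Note that $b$ is defined on $A_1\cup A_2$.

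We claim that $\chi(G[Q\cap A_2])>\log^6\ell$ for some cell $Q$. Otherwise, partition each $Q\cap A_2$ into at most $\log^6\ell$ independent sets $I_j$. The edges of $F$ contribute at most $\kappa M\log^6\ell$ to $\sum_j|N_{A_2}(I_j)|$, by Lemma \ref{lem:cells} (iii). The other edges contribute at most $20\Delta M$. As $|A_2|\ge M/4$, this contradicts $(*)$ and proves the claim.

By Proposition \ref{prop:ball}, the graph $G[Q\cap A_2]$ has a ball $D$, with centre $z_0$ and radius at most $2\log\ell$, such that $\chi(G[D])\ge\frac13\log^5\ell$. As $z_0$ has an $F$-neighbour on one of the chosen paths, there is a path $z_0z_1\dots z_\ell$ in $F$ with $z_1,\dots,z_\ell\in A_1$.

Put $\mu=120\log^2\ell$, and for $0\le j\le\ell$ let
\[ \psi(j)=j+\dist_B(b(z_0),b(z_j))+2 . \]
We have $\psi(0)=2$ and $\psi(\ell)>\ell$. By Lemma \ref{lem:return} (ii), consecutive values differ by at most $1+60\log\ell\le\mu$. So we can fix $j\ge1$ with $\ell-4\mu\le\psi(j)\le\ell-3\mu$.

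For $u\in D$ let $f(u)=\dist_B(b(u),b(z_j))$. Lemma \ref{lem:return} (ii) gives $|f(u)-f(z_0)|\le\mu$, so $f$ takes at most $2\mu+1$ values on $D$. For one of them, say $f_0$, the set $f^{-1}(f_0)$ induces a graph of chromatic number at least $(\log^5\ell)/(6\mu+3)\ge5\mu+2$. This graph has a subgraph $D'$ of minimum degree at least $5\mu$. Set
\[ k=\ell-(j+f_0+2),\qquad\text{so that}\qquad2\mu\le k\le5\mu . \]
A shortest path in $G[D]$ from $z_0$ to $D'$ has length at most $2\log\ell\le k$. We extend it greedily inside $D'$ to a path of length exactly $k$, ending at some vertex $u$ of $D'$.

Now travel from $u$ to $z_0$ along this path, and then along $z_0z_1\dots z_j$. Move to $b(z_j)$, follow a shortest path in $G[B]$ to $b(u)$, and return to $u$. As $A_2$, $A_1$ and $B$ are disjoint, we obtain a cycle, and its length is $k+j+f_0+2=\ell$. This contradiction completes the proof.
\end{proof}

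\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $k=\lceil10/\eps\rceil$, and let $\ell$ be large in terms of $\eps$. With $h$ and $\kappa=72(2N^{1/h})^{1+1/k}$ as in Lemma \ref{lem:partition}, that lemma and Lemma \ref{lem:key} give
\[ N\le48k\cdot10^6\big(\ell+\kappa\log^6\ell\big)\alpha(G). \]
Considering the cases $\kappa\le\sqrt\ell$ and $\kappa>\sqrt\ell$ separately, we see that $\kappa\log^6\ell\le\ell+\kappa^{1+1/k}$. The theorem follows, as $(1+1/k)^2/h\le(2+\eps)/\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose $G$ is $C_\ell$-free with $N$ vertices and $\alpha(G)<n$. Apply Theorem \ref{thm:upper} with $\eps/2$, obtaining a constant $C_1\ge1$, and put $\delta=(2+\eps/2)/\ell$. Then $N\le2C_1\ell n$ or $N^{1-\delta}\le2C_1n$. For large $\ell$, the second case gives $N\le4C_1^2n^{1+(2+\eps)/\ell}$. This proves the upper bound, for either parity of $\ell$.

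For the lower bound, \eqref{eq:CH} gives $r(C_\ell,K_n)\ge\ell n/2$. So it suffices to show that $r(C_\ell,K_n)\ge n^{1+(2-\eps)/\ell}$ for large odd $\ell$. Let $C_2$ be the constant in Theorem \ref{thm:lower}. If $n\ge C_2^\ell$, that theorem applies. If not, then $n^{2/\ell}\le C_2^2\le\ell/2$ for large $\ell$, and \eqref{eq:CH} suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
In (i) we have $n^{(2+\eps/2)/\ell}\le(\log n)^{(2+\eps/2)/(2+\eps)}\le\ell$ for large $n$, so we can apply the upper bound of Theorem \ref{thm:main} with $\eps/2$.

For (ii), let $\ell_0=\lfloor(2-\eps)\log n/\log\log n\rfloor$. Then $n^{1/\ell_0}\ge(\log n)^{1/(2-\eps)}$, so for large $n$ we may apply Theorem \ref{thm:lower} with $\eps/2$ and $\ell_0$. The resulting graph has no odd cycle of length at most $\ell_0$ and no independent set of size $n$. Its order is at least $n(\log n)^{(2-\eps/2)/(2-\eps)}\ge n(\log n)^{1+\eps/4}$.
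\end{proof}

\section{Concluding remarks}

Theorem \ref{thm:lower} also shows that ball growing is asymptotically optimal for graphs of large odd girth. Suppose $\ell$ is odd and an $N$-vertex graph has no odd cycle of length at most $\ell$. Its balls of radius $(\ell-1)/2$ are bipartite, so the argument of Proposition \ref{prop:ball}, with growth factor $N^{2/(\ell+1)}$, gives an independent set of size at least $N^{1-2/(\ell+1)}/2$. Hence the least order of such a graph $G$ with $\alpha(G)\le v(G)/k$ is $k^{(1/2+o(1))\ell}$, however $k$ and $\ell$ tend to infinity.

Keevash, Long and Skokan \cite{KLS} asked for the asymptotic value of the $\ell$ that minimises $r(C_\ell,K_n)$. Theorem \ref{thm:threshold} shows that the minimiser among odd lengths is at least $(2-o(1))\log n/\log\log n$, and that any odd length asymptotic to $c\log n/\log\log n$ with $c>2$ attains the minimum over odd lengths up to a constant factor. A full answer would need control of the constant in Theorem \ref{thm:threshold} (i), which our proof does not provide.

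For even $\ell$, Theorem \ref{thm:threshold} (i) and the lower bound in \cite{KLS} place the threshold for $r(C_\ell,K_n)=O(\ell n)$ between $1-o(1)$ and $2+o(1)$ times $\log n/\log\log n$. Our construction does not help here, since it contains many short even cycles. It meets the Moore bound asymptotically only in the distance from $x$ to $\sigma x$, whereas an even analogue would seem to require graphs whose girth is close to that bound. Our methods also say nothing new about Erd\H{o}s's question of whether $r(C_4,K_n)=O(n^{2-c})$ for some $c>0$.

\end{document}
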